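\documentclass[a4paper,UKenglish]{lipics}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\FO}{\mathbf{FO}}
\newcommand{\MSO}{\mathbf{MSO}}
\newcommand{\MOD}{\mathbf{FO{+}MOD}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ba}{\bar\alpha}
\newcommand{\bb}{\bar\beta}

\title{Canonical tree transductions and $\FO$-definability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  From any $\MSO$-transduction of finite trees, we compute an equivalent
  one whose formulas belong to every logic in which the function can be
  defined. A logic is here any class of regular queries closed under
  first-order operations and under grafting fixed trees. Definability of
  regular functions therefore reduces to definability of regular languages,
  for all these logics at once. In particular, aperiodicity of regular
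  tree-to-tree functions is decidable, and their $\FO$-definability problem
  is equivalent to the one for regular tree languages.
\end{abstract}

\section{Introduction}

Whether a regular language is definable in a given logic can usually be
read from one canonical object. For first-order logic ($\FO$) on words, the
object is the syntactic monoid, which has to be aperiodic
\cite{Sch65,MP71}.

The counterparts of regular languages among functions are the
\emph{regular functions}, those realized by transductions in monadic
second-order logic ($\MSO$) \cite{Cou94}. On words they are the functions of
deterministic two-way transducers \cite{EH01}, and on trees those of macro
tree transducers of linear size increase \cite{EM03}. Carton and Dartois
\cite{CD15} proved that $\FO$-transductions of words match aperiodic two-way
transducers. This identifies the first-order machines, but gives no test for
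first-order functions. Their paper ends by asking for such a test, for a
treatment of other logics, and for a canonical object attached to a function.

The difficulty is that a transduction describes more than a function. It
also says which input node produces each output node. This choice of
\emph{origins} can be arbitrarily complicated even when the function is
simple, and equivalent transductions may make unrelated choices.

\subsection*{Contribution}

We construct a canonical object for regular functions from trees to trees.
Every such function $f$ has a computable transduction $T_f$ such that
$f$ is definable in a logic if and only if the formulas of $T_f$ belong to
that logic. The same $T_f$ serves for $\FO$, for $\FO$ with modular counting,
for chain logic, for aperiodic queries, and for every other logic satisfying
a few closure properties. Origins can thus always be chosen so that they
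need no expressive power beyond what the function itself requires.

The proof starts from $f$ and applies operations that preserve definability
in every logic. The one that is not routine \emph{superposes} outputs that
differ in a bounded number of places. Together with compactness for word
equations, it lets us separate the part of the output that is due to a
subtree from the part that is due to its context, without consulting any
origins. These separations give enough landmarks to rebuild the output.

Our algorithm is a terminating search, and we give no complexity bound. We
also do not decide $\FO$-definability of regular tree languages, for which no
algorithm is known (see \cite{Blu24}). We show that the problem for
functions is exactly as hard.

\subsection*{Related work}

The closest result concerns one-way transducers on words. Reutenauer and
Sch\"utzenberger \cite{RS91} attached canonical bimachines to rational
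functions. Filiot, Gauwin and Lhote \cite{FGL19} used them to transfer
decidability from classes of languages to classes of rational functions. The
two successive extensions in our Theorem~\ref{thm:split} are modelled on the
two successive minimizations of a bimachine.

Boja\'nczyk \cite{Boj14} decided $\FO$-definability of regular word functions
when the origins are prescribed. Colcombet, Dou\'eneau-Tabot and Lopez
\cite{CDL23} decided it for $\mathbb{Z}$-polyregular functions, whose values
are integers. First-order transductions have been characterized by streaming
transducers on words \cite{FKT14} and by combinators on trees \cite{BD20}.
Recent work studies minimal streaming transducers \cite{BP26}, and describes
regular functions by two-party protocols \cite{YBLS26} akin to our
splittings.

Three of our tools have known antecedents. Filiot, Jecker, L\"oding and
Winter \cite{FJLW23} showed that equivalent word transducers have bounded
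delay outside periodic factors. Lemmas \ref{lem:delay} and~\ref{lem:ident}
adapt this idea to trees, with a different proof. The $\MSO$ case of
Lemma~\ref{lem:dim} is known \cite{GLN25}. Compactness for word equations was
applied to transducers by Culik and Karhum\"aki \cite{CK87}.

\subsection*{Structure}

Section~\ref{sec:def} introduces logics, transductions and splittings, and
Section~\ref{sec:main} states the main theorem. Section~\ref{sec:sup} deals
with superposition. Section~\ref{sec:derived} derives a logic from a
function, and Section~\ref{sec:back} defines the function in this logic. The
auxiliary lemmas of Section~\ref{sec:sup} are proved in the appendix.

\section{Definitions}\label{sec:def}

Throughout, \emph{bounded} means bounded by a constant that does not depend
on the input.

\subsection{Logics}

Input trees are finite trees over a fixed ranked alphabet. Their signature
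consists of the labels, the ancestor order and the $i$-th child relations.
Words are the trees whose nodes all have rank one, except for a final marker.
An \emph{input} is a tree with an assignment of nodes to finitely many
variables, its \emph{parameters}, which we often leave implicit. A
\emph{query} is a set of inputs. A node $x$ decomposes an input $t$ as
$c[s]$, where $s=t_x$ is the subtree at~$x$ and $c$ is the context at~$x$.
Each parameter is carried by exactly one of $c$ and $s$, and we only write
$c[s]$ when this is so.

\begin{definition}[Logic]
  A \emph{logic} is a set $\cL$ of $\MSO$-definable queries that contains the
  atomic queries and is closed under Boolean operations, first-order
  quantification, adding and renaming variables, and \emph{grafting}. The
  last condition means the following. Let $\varphi\in\cL$, and fix a context
  $c_0$ and a tree $s_0$, each carrying some variables of $\varphi$. Write
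  $c[s]$ for the decomposition at a new variable~$x$. Then $\cL$ contains the
  queries
  \begin{itemize}
  \item ``the remaining variables lie in $s$, and $c_0[s]$ satisfies $\varphi$'';
  \item ``the remaining variables lie in $c$, and $c[s_0]$ satisfies $\varphi$''.
  \end{itemize}
\end{definition}

\begin{example}\label{exa:logics}
  By relativization, $\FO$ and $\MSO$ are logics. So are $\MOD$, which has
  modular counting quantifiers, and chain logic, whose set variables range
  over chains.

  An $\MSO$-definable query is \emph{aperiodic} if, for some $n$, it never
  distinguishes $c[p^n[s]]$ from $c[p^{n+1}[s]]$, where the context $p$
  carries no variable. These queries form a logic: a quantifier replaces $n$
  by $2n+1$, and grafting either keeps or discards the whole of~$p^n$.
  Aperiodicity can be tested on the minimal automaton. It coincides with
  $\FO$-definability on words and is strictly weaker on trees \cite{Pot95}.
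\end{example}

A function with finitely many values is $\cL$-definable if its level sets are
in $\cL$. Given finitely many queries of $\cL$, two trees carrying the same
variables have the same \emph{type} if these queries do not distinguish them
in any context. Types of contexts are defined dually. There are finitely many
types, so they are separated by finitely many fixed contexts and trees. By
grafting, the types of the subtree and of the context at $x$ are
$\cL$-definable functions of $x$.

\subsection{Transductions}

Output trees are finite, ordered and labelled, and the outputs of a function
have a bounded number of children per node. This includes ranked trees and
words. We write $|r|$ for the number of nodes of a tree~$r$.

\begin{definition}[$\cL$-transduction]
  An \emph{$\cL$-transduction} has a finite set $C$ of copies. Its output
  nodes are pairs $(i,x)$, where $i\in C$ and $x$ is an input node, called
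  the \emph{origin}. Queries of $\cL$ specify which pairs are present, their
  labels, the ancestor order and the depth-first order. A function is
  \emph{$\cL$-definable} if an $\cL$-transduction realizes it, and
  \emph{regular} if it is $\MSO$-definable.
\end{definition}

Functions may have parameters. Partial functions are made total by a special
one-node output~$\bot$. Applying an $\FO$-transduction to the disjoint union
of the outputs of several $\cL$-transductions gives an $\cL$-transduction.
Grafting applies to functions too: if $g$ is $\cL$-definable, then so are
$g(c_0[s])$ and $g(c[s_0])$ as functions of $(t,x)$. The nodes produced by
the fixed part become extra copies of~$x$.

\begin{example}\label{exa:origins}
  Map a binary tree with $n$ leaves to the word $a^n$. One transduction
  produces a letter at each leaf. Another does so only when the input is in
  some regular language; otherwise it produces a letter at each inner node
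  and one more at the root. The function is first-order, however complicated
  the second transduction is. In contrast, $a^n\mapsto a^{\lfloor n/2\rfloor}$
  is not first-order (see Example~\ref{exa:half}), although inverse images
  of $\FO$ languages under it are $\FO$ languages.
\end{example}

Besides standard facts on $\MSO$ and Parikh's theorem, we use two results.
\begin{itemize}
\item \emph{Equivalence} \cite{EM06}. It is decidable whether two
  $\MSO$-transductions from trees to trees realize the same function.
\item \emph{Compactness} \cite{AL85,Gub86}. Every system of word equations
  with finitely many unknowns, and constants from a finite alphabet, has the
  same solutions as one of its finite subsystems.
\end{itemize}

\subsection{Tags and splittings}

The \emph{word} of an output tree lists an opening and a closing \emph{tag}
for each node, in depth-first order. A label is a pair of an opening and a
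closing letter, one for each tag; an ordinary label $b$ stands for
$(b,\bar b)$. The \emph{rank} of a tag is its position in the word. The
\emph{excess} of a factor is its number of opening tags minus its number of
closing tags. The \emph{height} at a position is the excess of the prefix
ending there.

\begin{example}
  Definability of a tree function is stronger than definability of its word.
  Map $a^nb^k$, for $n,k\ge1$, to a branch of $2(n+k)$ ternary nodes that
  runs through the middle children. The left children are leaves labelled
  alternately $0$ and~$1$. The right children are leaves labelled $0$, except
  for the $n$-th one. The word of this tree is $\FO$-definable. The tree is
  not, since the siblings of the exceptional leaf reveal the parity of~$n$.
\end{example}

Let $L\ge1$. A position $j$ of a word $w$ is an \emph{$L$-break} if $j\le L$
or $w[j]\ne w[j-L]$. A factor without breaks has period $L$. When $L$ is
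fixed, $Z_R(r)$ denotes the set of nodes of $r$ at distance at most $R$ from a
node one of whose tags is a break. The root always belongs to $Z_0(r)$.

For tuples of words $\ba=(\alpha_0,\dots,\alpha_n)$ and
$\bb=(\beta_1,\dots,\beta_n)$, put
\[ \ba\bowtie\bb=\alpha_0\beta_1\alpha_1\cdots\beta_n\alpha_n . \]
This is a \emph{splitting} of a tree $r$ if it is the word of $r$ and each
node has both tags in the pieces $\alpha_i$, or both in the pieces $\beta_i$.
A \emph{rectangle} is a product $\gamma\times\sigma$ of a set of contexts and
a set of trees.

\begin{lemma}\label{lem:origin}
  Let $S$ be an $\MSO$-transduction. Contexts and trees can be partitioned
  into finitely many $\MSO$-definable \emph{classes} with the following
  property. On each product $\gamma\times\sigma$ of classes, the tags with
  origin in $s$ and those with origin in $c$ form a splitting
  $\ba^{\gamma\sigma}(s)\bowtie\bb^{\gamma\sigma}(c)$ of $S(c[s])$. The nodes
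  with origin in $s$, their labels and the order of their tags depend only on
  $s$ and $\gamma$, and symmetrically for $c$.
\end{lemma}

\begin{proof}
  Use types for the formulas of $S$. The \emph{colour} of a possible tag
  consists of its copy, whether it opens or closes, and the type of its side
  ($c$ or $s$) with the origin marked. The class of a side consists of its
  type and its set of colours. The order between tags from different sides
  depends only on their colours. So the maximal blocks of tags from one side
  are unions of colours, in a sequence determined by the two classes. Labels
  and order within one side depend on the other side only through its type.
\end{proof}

\section{Main result}\label{sec:main}

\begin{theorem}\label{thm:main}
  From an $\MSO$-transduction realizing a function $f$ from trees to trees,
  one can compute an $\MSO$-transduction $T_f$ realizing $f$ such that, for
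  every logic~$\cL$,
  \[ f \text{ is $\cL$-definable}\quad\Longleftrightarrow\quad
     \text{all queries of $T_f$ belong to $\cL$.} \]
\end{theorem}

The theorem follows from Theorems \ref{thm:sound} and~\ref{thm:complete}. We
can make $T_f$ depend on $f$ alone, by starting from the first transduction
for $f$ in a fixed enumeration.

\begin{corollary}
  Every regular tree function has a least logic in which it is definable. If
  membership in a logic $\cL$ is decidable for regular queries, then
  $\cL$-definability is decidable for regular tree functions.
\end{corollary}

\begin{corollary}
  For each of $\FO$, $\MOD$ and chain logic, the definability problems for
  regular tree functions and for regular tree languages reduce to each other.
\end{corollary}

\begin{proof}
  Encode the variables of each query of $T_f$ in the labels. Conversely, a
  language is definable if and only if its characteristic function is.
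\end{proof}

\begin{corollary}
  It is decidable whether a regular function from trees to trees is definable
  by aperiodic queries. It is decidable whether a regular function from words
  to trees is $\FO$-definable, and whether it is $\MOD$-definable.
\end{corollary}

\begin{proof}
  Membership is decidable in these logics, by Example~\ref{exa:logics} and by
  \cite{Sch65,MP71,STT95}.
\end{proof}

When the outputs are words as well, this answers the decision question of
\cite{CD15}, through the equivalence proved there. (The final marker only
matters for the value on the empty word.)

\section{Superposition of transductions}\label{sec:sup}

Fix a logic $\cL$. We first give tools for counting, for comparing equivalent
transductions, and for rebuilding an output from its non-periodic part.

\subsection{Counts}

An \emph{$\cL$-count} is a function $N(t)=\sum_{y\in t}\omega(t,y)$, defined
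on a set of inputs belonging to $\cL$, where $\omega$ is $\cL$-definable and
takes finitely many integer values. Counts include the $\cL$-definable
functions with finitely many integer values. They are closed under sums and
under multiplication by such functions. The rank of a tag of an
$\cL$-transduction, and the height at this tag, are $\cL$-counts with its
origin as a parameter.

\begin{lemma}\label{lem:count}
  Let $N$ be an $\cL$-count.
  \begin{enumerate}
  \item[(a)] If all values of $N$ are non-negative multiples of $p$, then
    $N/p$ is the size of an $\cL$-definable set of copies of input nodes.
    Hence, if $N$ is bounded below or bounded above, every query $N\le k$ is
    in $\cL$.
  \item[(b)] If the query $N\ge0$ is $\MSO$-definable, then it is in $\cL$.
  \end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:dim}
  An $\cL$-definable set of tuples of nodes that has size $O(|t|)$ admits an
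  $\cL$-definable injection into $C\times t$, for some finite set $C$.
\end{lemma}

\subsection{Breaks and charts}

\begin{lemma}\label{lem:delay}
  Suppose that $\ba(s)\bowtie\bb(c)=\ba'(s)\bowtie\bb'(c)$ for all $(c,s)$ in
  a rectangle. There is $L_0$ such that the following holds for each multiple
  $L$ of $L_0$. In every prefix of this word, the numbers of $L$-breaks lying
  in the pieces of $\ba(s)$ and in those of $\ba'(s)$ have a bounded
  difference.
\end{lemma}

\begin{lemma}\label{lem:ident}
  Let $S$ and $T$ be equivalent $\MSO$-transductions. There is $L_0$ such
  that, for each multiple $L$ of $L_0$ and each $R$, the isomorphism between
  $S(t)$ and $T(t)$ is $\MSO$-definable on~$Z_R$.
\end{lemma}

\begin{definition}[Chart]
  An \emph{$\cL$-chart} of a function $g$ is an $\cL$-definable set of
  \emph{addresses}, each denoting a node of $g(t)$. An address is a tuple of
  input nodes of fixed length, with an index from a finite set. We require
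  that the label of the denoted node be $\cL$-definable, that the ranks of
  its two tags be $\cL$-counts, and that the comparisons between these ranks
  for two addresses be $\MSO$-definable.
\end{definition}

\begin{lemma}\label{lem:chart}
  For every $L$ there is $R$ with the following property. If a regular
  function $g$ has an $\cL$-chart that gives an address to every node of
  $Z_R(g(t))$, then $g$ is $\cL$-definable.
\end{lemma}

\subsection{Close functions}

\begin{definition}[Superposition]
  Functions $g_1,\dots,g_m$ are \emph{close} if they are realized by
  $\MSO$-transductions $S_1,\dots,S_m$ with the following property, for some
  constant $K$. Call a node $(i,x)$ \emph{shared} if it belongs to all the
  $S_k(t)$. The shared nodes have the same labels and the same order of tags
  in all outputs, and each output has at most $K$ other tags.

  Let $w_k$ be the word of $g_k(t)$, padded with blanks on both sides. The
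  \emph{superposition} of these functions is the tree $g_1(t)$ in which the
  tag of rank $j$ receives the letter $(w_k[j..j+K])_{k\le m}$.
\end{definition}

\begin{theorem}\label{thm:sup}
  The superposition of close $\cL$-definable functions is $\cL$-definable.
\end{theorem}

Closeness matters. The first-order functions mapping $a^nb^k$ to $(ab)^{n+k}$
and to $a^n$ reveal the parity of $n$ when they are written one above the
other.

\begin{proof}
  Let $G$ be the superposition, and let $T_k$ be an $\cL$-transduction for
  $g_k$. Outputs of bounded size can be handled separately, so we assume that
  shared tags exist. We use the following facts.
  \begin{itemize}
  \item Every tag is within $K$ positions of a shared tag. The ranks of a
    shared tag in two words differ by at most $K$. The heights of two words
    at the same position have a bounded difference.
  \item The distances between two shared nodes in two outputs differ by at
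    most $K$. Indeed, the distance counts the nodes that are ancestors of
    exactly one of them.
  \item Tags at distance $e$ in a word belong to nodes at distance at most
    $2e$.
  \end{itemize}
  The rank of a tag of $S_k$ is the number of shared tags up to it, plus a
  bounded $\MSO$-definable term. Comparisons between ranks in $S_k$ and in
  $S_l$, with any fixed offset, are therefore $\MSO$-definable. In
  particular $G$ is regular, effectively.

  \smallskip\noindent\emph{Positions.}
  Choose $L$ by Lemma~\ref{lem:ident} for all pairs $(S_k,T_k)$. For
  $R\ge L$, let $Y_R^k$ be the set of integers within distance $R$ of the
  rank of a tag of a node of $Z_R(g_k(t))$. Put $Y_R=\bigcup_kY_R^k$. We name
  an element of $Y_R^k$ by $k$, a tag of $T_k$ and an offset. Its value is an
  $\cL$-count. Comparisons between names, with fixed offsets, are
  $\MSO$-definable through the $S_k$. By Lemma~\ref{lem:count}(b) they are in
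  $\cL$. Around an element of $Y_R^k$, any bounded window of $w_k$ can be read
  from $T_k$. Moreover,
  \begin{equation}\label{eq:period}
    w_k[i]=w_k[i-L]\qquad\text{whenever } i\notin Y_R^k.
  \end{equation}

  For each $R$ there is $R'\ge R$ such that all but boundedly many elements
  of $Y_R$ belong to $\bigcap_lY_{R'}^l$. To see this, note that each element
  of $Y_R^k$ stems from a break $i$ of $w_k$, and that a break accounts for
  boundedly many elements. For all but boundedly many breaks, the tags
  $i-L,\dots,i$ are shared and consecutive in all words. Such a break is a
  break of every $w_l$. The facts above then place the elements that stem
  from it in $Y_{R'}^l$, for a suitable $R'$.

  \smallskip\noindent\emph{Letters.}
  Put $W_l(j)=w_l[j-L+1..j]$. We show that $W(j)=(W_l(j))_{l\le m}$ is an
  $\cL$-definable function of $j\in Y_R$. If $j\in\bigcap_lY_{R'}^l$, it can
  be read from the $T_l$. This covers the least element of $Y_R$ and leaves
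  boundedly many others. It thus suffices to obtain $W(j)$ from $W(j')$, where
  $j'$ is the predecessor of $j$ in $Y_R$, and to iterate a bounded number of
  times.

  By \eqref{eq:period}, $W_l(j-1)$ is $W_l(j')$ rotated by $j-1-j'$. If
  $j-j'$ is below a fixed threshold, its value is definable. If the threshold
  is large enough, then in the other case the interval between $j'$ and $j$
  lies inside all the words. It also contains $L$ shared tags that are
  consecutive in all of them. The words $W_l(j')$ are then conjugate, so
  their primitive roots have a common length~$p$. For some $k$ we have
  $j\in Y_R^k$, and we can read $W_k(j-1)$. This determines $j-1-j'$ modulo
  $p$, and hence $W(j-1)$. Finally, $w_l[j]$ is read from $T_l$ if
  $j\in Y_R^l$, and is given by \eqref{eq:period} otherwise.

  \smallskip\noindent\emph{Heights.}
  Let $h$ be the height in $w_1$, with blanks contributing zero. Put
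  $H(i)=\sum_{e<L}h(i-e)$. Then $H(i)-H(i-1)$ is the excess of $W_1(i)$, and
  $Lh(i)-H(i)$ is determined by $W_1(i)$. Let $i\in Y_R$ be a position of
  $w_1$, and let $b\le i$ be the last break of $w_1$ up to $i$. We have
  \[ H(i)=H(b)+(i-b)\cdot\operatorname{excess}(W_1(b)). \]
  Since $h(b)$ is an $\cL$-count through $T_1$, the function $Lh(i)$ is an
  $\cL$-count.

  \smallskip\noindent\emph{Nodes.}
  Let $E_R$ be the set of pairs $j<j'$ of positions of $w_1$ with the
  following property. For some $k$ and some $u\in Z_0(g_k(t))$, each of $j$
  and $j'$ is within distance $R$ of a tag of a node of $g_k(t)$ at distance
  at most $R$ from $u$. This is an $\cL$-definable subset of $Y_R^2$. For
  $(j,j')\in E_R$ and $j\le i\le j'$, the difference $h(i)-h(j)$ is bounded
  below. This is clear for the height in $w_k$, and it transfers to $w_1$.
  By Lemma~\ref{lem:count}(a), we can compare $h(i)-h(j)$ with constants in
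  $\cL$ when $i\in Y_{R+L}$.

  The positions $j$ and $j'$ are the two tags of a node of $g_1(t)$ exactly
  when $w_1[j]$ is opening, $h(j')=h(j)-1$, and $h(i)\ge h(j)$ for
  $j\le i<j'$. It suffices to test the positions $i$ within distance $L$ of
  $j$, of $j'$ or of a break of $w_1$. At any other position,
  $h(i+L)-h(i)=h(i)-h(i-L)$, so the minimum cannot be attained there for the
  first time. The matched pairs of $E_R$ are therefore $\cL$-definable, and
  they form an $\cL$-chart of~$G$.

  Let $R_0$ be given by Lemma~\ref{lem:chart}. A break $i$ of the word of
  $G(t)$ is within $K+L$ positions of a tag of some $u\in Z_0(g_k(t))$, for
  some $k$. Consider a node of $G(t)$ within distance $R_0$ of the node
  of~$i$, with tags $j<j'$. Choose shared tags near $i$, $j$ and $j'$. Their
  nodes are at bounded mutual distance in $g_1(t)$, hence in $g_k(t)$, where
  the first one is at bounded distance from~$u$. Thus $(j,j')\in E_R$ if $R$
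  is large enough, and Lemma~\ref{lem:chart} applies.
\end{proof}

\section{From a regular function to its derived logic}\label{sec:derived}

Fix a regular function $f$. We collect what can be observed from $f$ without
using origins.

\begin{definition}[Derived functions and queries]
  Let $\cF$ be the least class of functions, and $\cD$ the least logic, such
  that:
  \begin{enumerate}
  \item $\cF$ contains $f$ and all $\cD$-definable functions;
  \item $\cF$ is closed under grafting and under adding and renaming
    parameters;
  \item $\cF$ is closed under applying an $\FO$-transduction to a tuple of
    outputs;
  \item $\cF$ is closed under superposition of close functions;
  \item if $g,g'\in\cF$ and $|g|-|g'|$ is bounded, then the queries
    $|g|-|g'|=k$ are in $\cD$.
  \end{enumerate}
  We call the members of $\cF$ and $\cD$ \emph{derived}.
\end{definition}

By rules 3 and~5, every $\FO$ property of the output of a derived function is
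a derived query. By rules 1 and~3, derived functions can be combined by a
case distinction on derived queries.

\begin{example}\label{exa:half}
  Let $f(a^n)=a^{\lfloor n/2\rfloor}$. Grafting derives $g(a^n)=f(a^{n+1})$.
  The difference $|g|-|f|$ is the parity of $n$, which is thus a derived
  query. By the next theorem, $f$ is not first-order.
\end{example}

\begin{theorem}\label{thm:sound}
  If $f$ is $\cL$-definable, then $\cD\subseteq\cL$. Moreover, formulas for
  the queries of $\cD$ can be enumerated effectively from a transduction
  for~$f$.
\end{theorem}

\begin{proof}
  The $\cL$-definable functions and the logic $\cL$ satisfy the five rules.
  For rule~4 this is Theorem~\ref{thm:sup}, and for rule~5 it is
  Lemma~\ref{lem:count}(a). This proves the inclusion. Taking $\cL=\MSO$ shows
  that all derived functions are regular.

  We enumerate derivations, representing functions by $\MSO$-transductions
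  and queries by formulas. All operations are effective, and each side
  condition has a certificate that can be checked. That the outputs of a
  transduction are trees with at most $d$ children per node is the validity
  of an $\MSO$ formula. For rule~4, we guess $S_1,\dots,S_m$ and $K$. We check
  the condition on shared nodes, which is expressible in $\MSO$, and the
  equivalence of $S_k$ with $g_k$. For rule~5, we guess formulas for the level
  sets. We check that they partition the inputs, and that each has the
  claimed difference of sizes. The latter is an equivalence between two
  transductions with unary output.
\end{proof}

\section{From the derived logic to a transduction}\label{sec:back}

It remains to prove that $f$ is $\cD$-definable. The splittings of
Lemma~\ref{lem:origin} depend on a transduction and need not be derived. We
first replace them by derived ones.

\subsection{Test sets}

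\begin{lemma}\label{lem:test}
  Let $g$ be regular, and let $\gamma$ be a set of contexts carrying the same
  parameters. For each $c\in\gamma$, let $\bb(c)$ be an $n$-tuple of words
  whose concatenation is well bracketed. There is a finite set
  $\gamma_0\subseteq\gamma$ such that, for all $s$ and $\ba$, if
  $\ba\bowtie\bb(c)$ is a splitting of $g(c[s])$ for every $c\in\gamma_0$,
  then it is so for every $c\in\gamma$. The same holds with the roles of
  contexts and trees exchanged.
\end{lemma}

\begin{proof}
  Apply Lemma~\ref{lem:origin} to a transduction for $g$, and write $[c]$ for
  the class of $c$. For each class $\sigma$ of trees, consider the system
  \[ \ba\bowtie\bb(c)=\bar\xi^{[c]}\bowtie\bb^{[c]\sigma}(c)
     \qquad(c\in\gamma). \]
  Its unknowns are the components of $\ba$ and of one tuple
  $\bar\xi^{\gamma'}$ for each class $\gamma'$. By compactness, finitely many
  of these equations imply all the others. Put their contexts in $\gamma_0$.
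  For $s\in\sigma$, substitute $\ba^{\gamma'\sigma}(s)$ for
  $\bar\xi^{\gamma'}$. The right-hand sides become the words of the trees
  $g(c[s])$. So equality of words on $\gamma_0$ implies equality on $\gamma$.

  Consider a tuple whose concatenation is well bracketed. Its \emph{links}
  are the pairs of distinct pieces that contain two matching tags. In the
  shuffle of two such tuples, each tag is matched within its own tuple if and
  only if no link of one tuple crosses a link of the other. It therefore
  suffices to add to $\gamma_0$ one context for each set of links that occurs
  among the $\bb(c)$. The other statement is symmetric.
\end{proof}

\subsection{Derived splittings}

\begin{theorem}\label{thm:split}
  For each $g\in\cF$ there is $g^\sharp\in\cF$, with one more parameter $x$,
  such that:
  \begin{itemize}
  \item $g^\sharp(t,x)$ is the tree $g(t)$ with each tag numbered by the
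    piece that contains it in a certain splitting;
  \item the decompositions $t=c[s]$ at $x$ are partitioned into finitely many
    rectangles, on each of which this splitting has the form
    $\ba(s)\bowtie\bb(c)$.
  \end{itemize}
\end{theorem}

\begin{proof}
  Take an $\MSO$-transduction $S$ for $g$, with the classes and splittings of
  Lemma~\ref{lem:origin}. Fix a product $\gamma\times\sigma$ of classes. We
  enlarge it to a derived rectangle, one side at a time. All contexts below
  carry the same parameters as those of $\gamma$, and all trees carry the
  remaining ones. Functions take the value $\bot$ on other inputs.

  \smallskip\noindent\emph{Enlarging $\sigma$.}
  Let $\gamma'$ be any class of contexts. Let $\sigma_{\gamma'}$ be the set of
  trees $s$ for which there is $\ba$ such that
  \begin{equation}\label{eq:fit}
    \ba\bowtie\bb^{\gamma'\sigma}(c)\text{ is a splitting of }g(c[s])
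    \text{ for all }c\in\gamma'.
  \end{equation}
  This set contains $\sigma$. By Lemma~\ref{lem:test}, it suffices to
  check \eqref{eq:fit} on finitely many contexts $c_1,\dots,c_m\in\gamma'$.
  The functions $g_k(s)=g(c_k[s])$ are derived by grafting. They are close on
  all trees $s$, because the $c_k$ are in one class and the nodes with origin
  in $s$ can be shared. Their superposition $G$ is thus derived.

  A solution $\ba$ is determined by the ends of its pieces in the word of
  $g_1(s)$. Whether given ends yield a solution is an $\FO$ property of
  $G(s)$. Indeed, the $\bb^{\gamma'\sigma}(c_k)$ are fixed, so a letter of
  $\alpha_i$ is shifted by a fixed amount from one word to another, and the
  equalities of words can be checked locally. The condition on matching tags
  is checked directly in $g_1(s)$. This also gives the links of $\ba$, which
  settle the condition for the other $g_k(s)$.

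  Hence $\sigma_{\gamma'}$ is derived. For $s\in\sigma_{\gamma'}$, let
  $\ba_{\gamma'}(s)$ be the solution whose tuple of ends is lexicographically
  least. The tree $g(c_1[s])$, numbered by the resulting splitting, is a
  derived function of $s$. Put
  $\sigma^*=\bigcap_{\gamma'}\sigma_{\gamma'}$. This derived set
  contains~$\sigma$.

  \smallskip\noindent\emph{Enlarging $\gamma$.}
  Let $\gamma^*$ be the set of contexts $c$ for which there is $\bb$ such that
  \[ \ba_\gamma(s)\bowtie\bb\text{ is a splitting of }g(c[s])
     \text{ for all }s\in\sigma^*. \]
  It contains $\gamma$, by \eqref{eq:fit}. Again it suffices to check finitely
  many trees $s_1,\dots,s_{m'}\in\sigma^*$.

  The derived functions $c\mapsto g(c[s_k])$ are close on \emph{all} contexts.
  This is why we intersected over all $\gamma'$. For $c$ in any class
  $\gamma'$, the tree $g(c[s_k])$ has the splitting
  $\ba_{\gamma'}(s_k)\bowtie\bb^{\gamma'\sigma}(c)$, whose first tuple is
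  constant. So we can share the nodes that $S$ produces from $c$ when a fixed
  tree of $\sigma$ fills the hole. As before, superposition shows that
  $\gamma^*$ is derived. It also selects a solution $\bb^*(c)$ for which the
  numbered tree $g(c[s_1])$ is a derived function of~$c$.

  \smallskip\noindent\emph{Combining the two sides.}
  On $\gamma^*\times\sigma^*$, the tree $g(c[s])$ has the splitting
  $\ba_\gamma(s)\bowtie\bb^*(c)$. Its numbered version is an
  $\FO$-transduction of the two numbered trees above. We keep the
  $\alpha$-nodes of the first and the $\beta$-nodes of the second, and order
  the tags by their piece and then by their original order.

  The finitely many rectangles $\gamma^*\times\sigma^*$ cover all
  decompositions. Define $g^\sharp$ using the first one that applies. The
  Boolean atoms of the sets $\gamma^*$ and of the sets $\sigma^*$ give the
  required partition.
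\end{proof}

\begin{lemma}\label{lem:size}
  For each $g\in\cF$, the size $|g|$ is a $\cD$-count.
\end{lemma}

\begin{proof}
  Let $B(x)$ be the number of nodes in the $\alpha$-pieces of
  $g^\sharp(t,x)$. Let $B'(x)$ be the number of nodes with origin in $t_x$, in
  some $\MSO$-transduction for $g$. Intersect a rectangle of
  Theorem~\ref{thm:split} with one of Lemma~\ref{lem:origin}. There, $B-B'$
  depends only on $s$. Counting the other nodes shows that it also depends
  only on $c$. So $B-B'$ is bounded.

  It follows that $\omega(x)=B(x)-\sum_iB(x_i)$ is bounded, where the $x_i$
  are the children of~$x$. Take the $x_i$ as additional parameters. After
  adding one, the two terms of this difference are sizes of derived
  functions. By rule~5, $\omega$ is $\cD$-definable, and so is the bounded
  function $|g|-B(\mathrm{root})$. Finally,
  $B(\mathrm{root})=\sum_x\omega(x)$.
\end{proof}

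\subsection{Construction of the canonical transduction}

\begin{theorem}\label{thm:complete}
  The function $f$ is $\cD$-definable.
\end{theorem}

\begin{proof}
  Let $S$ be an $\MSO$-transduction for $f$ with set of copies $C$. Let $U$ be
  one for $f^\sharp$. If we erase the numbers in $U$ and add $x$ to $S$ as an
  unused parameter, the two are equivalent. Choose $L$ to satisfy
  Lemma~\ref{lem:ident} for this pair. Choose it also to satisfy
  Lemma~\ref{lem:delay} on each intersection of a rectangle of $f^\sharp$
  with a rectangle of $S$. Let $K$ be a common bound for the differences in
  that lemma.

  Let $d$ be the maximal rank of an input letter, and put
  $M=2|C|+2Kd+2K+1$. We claim that every break of $f(t)$ is among the first
  $M$ breaks from the start of some piece of $f^\sharp(t,x)$, for some
  node~$x$.

  This is clear for the first $M$ breaks of the word. For a later break $j$,
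  consider the last $M$ breaks up to $j$ and their origins in $S$. Let $x$ be
  a lowest node such that more than $2K$ of these breaks have their origin in
  $t_x$. At most $2|C|+2Kd$ of them do, so more than $2K$ have their origin
  outside $t_x$. Apply Lemma~\ref{lem:delay} at both ends of the interval
  that they span. In $f^\sharp(t,x)$, at least one of them lies in an
  $\alpha$-piece and at least one lies in a $\beta$-piece. A piece therefore
  starts inside the interval, which proves the claim.

  Let $R$ be given by Lemma~\ref{lem:chart}. An address consists of a node $x$
  and an instruction of the following form: in $f^\sharp(t,x)$, take the
  $i$-th break from the start of the $k$-th piece, where $i\le M$, and follow
  a given walk of length at most $R$ from its node. There are finitely many
  instructions. Each is an $\FO$ formula that selects at most one node. By
  the claim, the addresses that select a node denote exactly the nodes of
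  $Z_R(f(t))$.

  These addresses form a $\cD$-chart. The existence and the label of the
  selected node are $\FO$ properties of $f^\sharp(t,x)$, and so are derived.
  The rank of either of its tags is the size of an $\FO$-transduction of
  $f^\sharp(t,x)$. It is a $\cD$-count by Lemma~\ref{lem:size}. By
  Lemma~\ref{lem:ident}, the corresponding node of $S(t)$ is $\MSO$-definable
  from the address, so the ranks for two addresses can be compared in $\MSO$.
  Lemma~\ref{lem:chart} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Using Theorem~\ref{thm:sound}, enumerate the $\cD$-transductions and test
  each for equivalence with the given one. By Theorem~\ref{thm:complete} the
  search succeeds; let $T_f$ be its result. If $f$ is $\cL$-definable, then
  the queries of $T_f$ belong to $\cD\subseteq\cL$. The converse holds because
  $T_f$ realizes~$f$.
\end{proof}

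Only the final search has to be effective. The test sets and the constants
chosen in this section serve to prove that it terminates.

\section{Conclusion}

For logics containing $\FO$ and closed under grafting, definability of
regular tree functions is a problem about languages. Any algorithm, or any
undecidability result, for tree languages in $\FO$, $\MOD$ or chain logic
carries over to functions.

Two questions remain. The first is quantitative: we have no bound on the size
of $T_f$, since both compactness and the final search hide their cost. The
second concerns fragments of $\FO$, such as the class $\mathcal{B}\Sigma_1$
mentioned in \cite{CD15}. Our argument uses first-order quantification at
almost every step and does not apply to them.

\newpage
\section*{Appendix}

\subsection*{Counts}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
  Use types for the domain of $N$ and for the queries $\omega(t,y)=k$.
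  Replacing one side of $c[s]$ by another of the same type preserves
  membership in the domain, and preserves all weights on the other side.
  Write $B(c,s)$ for the total weight of the nodes of $s$.

  (a) For the decomposition $c[s]$ at $x$, let $m(x)$ be the minimum of
  $B(c,s')$ over the trees $s'$ of the type of $s$. It exists because
  $N\ge0$. It depends only on the two types, so it is $\cL$-definable. With
  $x_i$ ranging over the children of $x$, put
  \[ \omega'(x)=\omega(x)-m(x)+\sum_im(x_i). \]
  Replacing each $t_{x_i}$ by a tree that attains $m(x_i)$ gives a tree of the
  type of $s$ and of weight $\omega(x)+\sum_im(x_i)$. Hence $\omega'(x)\ge0$.

  The number $\mu(x)=B(c,s)-m(x)$ is a difference of two values of $N$, so it
  is a multiple of $p$. So is $\omega'(x)=\mu(x)-\sum_i\mu(x_i)$. We have
  $N=m(\mathrm{root})+\sum_x\omega'(x)$, and $m(\mathrm{root})$ is itself a
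  value of $N$. Take $\omega'(x)/p$ copies of each node $x$, and
  $m(\mathrm{root})/p$ more copies of the root. For the second assertion,
  apply this to $N$ or $-N$ plus a constant, and count up to a threshold in
  first-order logic.

  (b) Suppose that, on a product of types, $N$ is a sum of terms that depend
  on different factors. Then one term cannot be unbounded above while another
  is unbounded below. Otherwise, by the pigeonhole principle, we could choose
  each of the two unbounded sequences within a single type for the query
  $N\ge0$. With the other factors fixed, this query would be constant on a set
  where $N$ takes both signs.

  Call $x$ \emph{wild} if $B(c,s')$ is unbounded in both directions as $s'$
  ranges over the type of $t_x$. If the root is not wild, then $N$ is bounded
  above or below on the type of $t$. Otherwise, take a wild node $x$ without
  wild children. Consider all inputs that have a node with the same label and
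  parameters as $x$, the same type of context, and the same types of subtrees
  at its children. On this set, $N$ is a constant plus one term for the
  context and one for each child.

  The term of the context is bounded, because $x$ is wild. The term of each
  child is bounded in at least one direction, and no two are unbounded in
  opposite directions. So $N$ is bounded above or below on this set. We have
  covered the domain by finitely many sets of $\cL$, and (a) applies on each.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dim}]
  We first note that an $\MSO$ query with unboundedly many answers has at
  least $n$ answers on some tree of size $O(n)$, for every $n$. Indeed, some
  coordinate takes unboundedly many values. By Parikh's theorem, the pairs
  consisting of the size of a tree and the number of these values form a
  semilinear set. One of its periods has a positive second component.

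  Use types for the query defining our set $X$. Call a type \emph{rare} if, in
  any tree or context carrying the parameters, there are boundedly many ways
  to place the variables of the tuple so as to obtain this type. For a tuple
  of $X$ and any node $x$, the type of the subtree or that of the context is
  rare. Otherwise the remark above, applied on both sides, gives inputs of
  size $O(n)$ with $n^2$ tuples in $X$.

  The context at the root has a rare type. Assign to the tuple the first
  node~$x$, in depth-first order, whose context has a rare type while the
  contexts at its children do not. The subtrees at these children have rare
  types. So boundedly many tuples are assigned to $x$. The assignment is
  $\cL$-definable, and we number these tuples lexicographically.
\end{proof}

\subsection*{Breaks and charts}

\begin{proof}[Proof of Lemma~\ref{lem:delay}]
  Let $w$ be the common word. Let $a$ and $a'$ be the concatenations of
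  $\ba(s)$ and $\ba'(s)$. Put $A_i(c)=|\beta_1(c)\cdots\beta_i(c)|$, and
  define $A'_i$ likewise. If position $q$ of $a$ lies in $\alpha_i$, then its
  position in $w$ is $\pi(q)=q+A_i(c)$. Define $\pi'$ likewise. Fixing one
  context shows that $a$ and $a'$ are obtained from the same word by deleting
  boundedly many letters.

  For each pair $(i,i')$ such that $A_i-A'_{i'}$ is not constant, fix two
  contexts on which it takes values $e_1<e_2$. Let $L_0$ be a common multiple
  of all these differences $e_2-e_1$, and let $L$ be a multiple of $L_0$. Let
  $e$ bound all the $|e_1|$ and $|e_2|$. Call $q$ \emph{interior} if all
  positions within distance $L+2e$ of $q$ lie in one piece $\alpha_i$ of $a$
  and in one piece $\alpha'_{i'}$ of $a'$. All but boundedly many positions
  are interior.

  Let $q$ be interior, and suppose that $A_i-A'_{i'}$ is not constant. The
  equalities for the two fixed contexts give $a[u]=a'[u+e_1]=a'[u+e_2]$ for
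  $q-L\le u\le q$. Hence $a[q-L..q]$ has period $e_2-e_1$, and $q$ is not a
  break of $a$. Therefore $\pi(q)-\pi'(q)$ is bounded on the interior breaks
  of $a$.

  Now fix a position $j$ of $w$. Each of the following numbers has a bounded
  difference with the next.
  \begin{enumerate}
  \item The number of breaks of $w$ up to $j$ that lie in the pieces of $\ba$.
  \item The number of breaks $q$ of $a$ with $\pi(q)\le j$.
  \item The number of breaks $q\le|a'|$ of $a$ with $\pi'(q)\le j$.
  \item The number of breaks $q$ of $a'$ with $\pi'(q)\le j$.
  \item The number of breaks of $w$ up to $j$ that lie in the pieces of $\ba'$.
  \end{enumerate}
  The first and last comparisons only lose positions near the start of a
  piece. The second uses the bound on $\pi-\pi'$ and the injectivity of these
  maps. The third holds because $\pi'(q)\le j$ defines a prefix, and $a$ and
  $a'$ differ by boundedly many insertions and deletions.
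\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ident}]
  Apply Lemma~\ref{lem:delay} to all intersections of the rectangles that
  Lemma~\ref{lem:origin} gives for $S$ and for $T$. This yields $L_0$ and, for
  each multiple $L$, a bound $K$. Let $y$ be a break of $S(t)$ and $y'$ a
  break of $T(t)$. Give each input node a weight: the number of breaks of $S$
  up to $y$ with this origin, minus the number of breaks of $T$ up to $y'$
  with this origin.

  The ranks of $y$ and $y'$ are equal exactly when the total weight is zero.
  In that case every subtree has weight in $[-K,K]$. A bottom-up automaton can
  compute these weights, reject when one leaves $[-K,K]$, and test for zero
  at the root. The isomorphism is thus $\MSO$-definable on $Z_0$. It extends to
  $Z_R$ by following the same walk, of length at most $R$, in both outputs.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chart}]
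  Put $P=L!$ and $R=3L+3P+2$. We first describe the shape of $r=g(t)$.

  \smallskip\noindent\emph{Anchors.}
  A node is \emph{heavy} if the word of its subtree contains a break of the
  word of $r$, and \emph{light} otherwise. In the word of a subtree, non-empty
  proper prefixes have positive excess and non-empty proper suffixes have
  negative excess. In a factor without breaks, all factors of length $L$ have
  the same excess. The word of a light subtree therefore has length at
  most~$L$.

  An \emph{anchor} is a node that is in $Z_0$ or has two heavy children.
  Equivalently, it is the least common ancestor of two nodes of $Z_0$,
  possibly equal. All anchors are in $Z_L$. Indeed, let $z_1$ and $z_2$ be
  heavy siblings with only light siblings between them. There is a break
  among the last $L$ tags of the subtree of $z_1$, or among the first $L$ tags
  of that of $z_2$. Otherwise these two factors, whose excesses have opposite
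  signs, would lie in one factor without breaks.

  \smallskip\noindent\emph{Paths.}
  Each heavy node that is not an anchor has exactly one heavy child. These
  nodes form paths $v_1,\dots,v_k$ between two anchors. The \emph{step}
  $q_i=(\lambda_i,\rho_i)$ is the context of bounded size that consists of
  $v_i$ and its light subtrees. Here $\lambda_i$ and $\rho_i$ are the words to
  the left and to the right of the heavy child.

  The word $\lambda_1\cdots\lambda_k$ has no break, so it has period $L$.
  Consider a position of this word followed by at least $L-1$ others. It
  starts some $\lambda_i$ exactly when it holds an opening tag that is not
  closed within these $L$ positions. The starts are therefore $L$-periodic in
  this range. If $e$ of them lie among the first $L$ positions, then
  $1\le e\le L$ and $\lambda_i=\lambda_{i+e}$ whenever $i+e\le k-L$. The same
  argument applies to the $\rho_i$. Thus the sequence of steps
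  $q_1\cdots q_{k-L}$ has period $P$.

  Call the path \emph{long} if $k\ge L+3P$. In that case, let $Q$ be the
  primitive root of the sequence $q_1\cdots q_P$, say of length $p$. It occurs
  in $q_1\cdots q_{k-L}$ only at offsets that are multiples of $p$. Let $k'$
  be the end of its last occurrence. Then $q_1\cdots q_{k'}=Q^n$ for some $n$.
  We can find $Q$ from the first $P$ steps, and then find $v_{k'+1}$ from the
  last $L+2P$ steps. Every node outside these contexts $Q^n$ is within
  distance $2L+3P+1$ of an anchor.

  \smallskip\noindent\emph{Rebuilding the output.}
  By Lemma~\ref{lem:count}(b), the order of the addressed tags is
  $\cL$-definable. By Lemma~\ref{lem:count}(a), so is each fixed distance
  between them. Keep the lexicographically least address of each node. This
  defines in $\cL$ the tree induced on the addressed nodes.

  An addressed tag is a break exactly when its rank is at most $L$, or the tag
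  $L$ positions earlier is addressed and has another letter. So we can define
  the breaks, and then the heavy nodes and the anchors. The induced tree agrees
  with $r$ within distance $2L+3P+1$ of every anchor. We can therefore define
  the long paths and, for each of them, the context $Q$ and the nodes $v_1$
  and $v_{k'+1}$.

  The difference between the ranks of the opening tags of $v_{k'+1}$ and $v_1$
  is an $\cL$-count, equal to $n\,|\lambda_1\cdots\lambda_p|$. Apply
  Lemma~\ref{lem:count}(a) separately for each value of $Q$. It gives an
  $\cL$-definable set of size $n$, with the address of $v_1$ as a parameter.
  Order this set by copy and depth-first order. Represent the nodes of $Q^n$
  by triples consisting of $v_1$, an element of this set, and a node of $Q$.
  Represent the other nodes of $r$ by their addresses.

  Labels, ancestor order and depth-first order are $\cL$-definable on these
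  tuples. There are $|r|=O(|t|)$ of them, because $g$ is regular.
  Lemma~\ref{lem:dim} turns this description into an $\cL$-transduction.
\end{proof}

\end{document}
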